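\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbf M}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\allowdisplaybreaks[2]
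\title{Uniqueness of tangent flows\\with immersed special Legendrian links}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a zero-Maslov Lagrangian mean curvature flow in a Calabi--Yau
threefold has a unique tangent flow at a singular point, provided that in one
tangent flow the part of each Lagrangian angle is a multiplicity-one cone whose
link has only transverse double points. We assume neither integrability nor
exactness, and parts of different angles may meet or coincide in any way. The
main step is a one-sided \L{}ojasiewicz inequality for two-cycles in $S^5$. It
comes from the sign of a second-order term in the area of a Lawlor neck.
\end{abstract}

\tableofcontents

\section{Introduction}

The programme of Thomas--Yau \cite{TY} and Joyce \cite{Joyce} seeks special
Lagrangians as limits of the Lagrangian mean curvature flow. Singularities cannot
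be avoided \cite{Neves2}, and in the zero-Maslov case every tangent flow at the
first singular time is a union of special Lagrangian cones \cite{Neves1}. To
describe such a singularity, one first needs to know that the tangent flow does
not depend on the sequence of rescalings. The closest earlier results are these.
\begin{enumerate}
\item \emph{Smooth links, static case.} A multiplicity-one tangent cone of a
minimal submanifold is unique if its link is smooth. Allard--Almgren \cite{AA}
proved this for integrable cones, and Simon \cite{Simon} in general.

\item \emph{Smooth links, flows.} Lotay--Schulze--Sz\'ekelyhidi \cite{LSS} proved
uniqueness for two transverse planes in a rational flow of surfaces. For exact
flows, Li--Sz\'ekelyhidi \cite{LS} treated special Lagrangian unions of
transverse planes in $\C^2$, and integrable cones with smooth connected link in
$\C^n$. See \cite{FH1,FH2} for smooth minimal cones, and cylinders over them, in
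flows without Lagrangian structure.

\item \emph{Immersed links, static case.} Collins--Li \cite{CL} treated certain
cylindrical special Lagrangian cones. Recently Li \cite{Li} proved uniqueness of
special Lagrangian tangent cones in $\C^3$ whose links have transverse double
points. He assumes that the link is Jacobi-integrable and that its double points
form a cactus graph.
\end{enumerate}

We treat flows with immersed links. The tangent flow is then singular along
rays, and small Lawlor necks can open along these rays. Its sheets may also carry
different Lagrangian angles.

Let $L_t$, $-1\le t<0$, be a smooth mean curvature flow of immersed Lagrangians
in a Calabi--Yau threefold with structure $(J,\omega,\Omega)$. We work near a
point $p$. We assume that there the immersions are proper and
\begin{equation}\label{eq:hyp}
\Omega|_{L_t}=e^{i\theta}\vol,\qquad |\theta|\le C_0,\qquad
\operatorname{Vol}(L_t\cap B_r)\le C_0r^3
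\end{equation}
for a smooth real function $\theta$ and all small balls $B_r$. These conditions
hold automatically for a compact zero-Maslov flow in a compact threefold or in
$\C^3$.

Put $\tau=-\log(-t)$, and let $M_\tau$ be the dilation of $L_t$ about $p$ by
$(-t)^{-1/2}$. Let $\mu_\tau$ be its volume measure with Gaussian weight, and let
$\nu_\tau$ be the image of this measure in $\C^3\times\R$ under $(x,\theta)$; see
Section~\ref{sec:flow}. By \cite{Neves1} (and \cite{LSS} for a curved ambient
space), the subsequential limits of $\nu_\tau$ have the form
\begin{equation}\label{eq:graded}
\nu_\infty=\sum_i (4\pi)^{-3/2}e^{-|x|^2/4}\|\mathbf C_i\|\otimes\delta_{\theta_i}.
\end{equation}
Here the $\theta_i$ are finitely many distinct real numbers, and $\mathbf C_i$ is
a special Lagrangian cone of phase $\theta_i$.

\begin{definition}
A special Legendrian immersion of a closed, possibly disconnected surface into
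$S^5$ is \emph{nodal} if it is an embedding apart from finitely many double
points, at each of which the two tangent planes span the contact plane. The
measure \eqref{eq:graded} is \emph{nodal} if each $\mathbf C_i$ is the
multiplicity-one cone over a nodal link $\Lambda_i$.
\end{definition}

No condition relates different $\mathbf C_i$. The following is the main result.

\begin{theorem}\label{thm:main}
Suppose that $\nu_{\tau_k}$ converges to a nodal measure $\nu_\infty$ for some
sequence $\tau_k\to\infty$. Then $\nu_\tau\to\nu_\infty$ as $\tau\to\infty$. In
particular the tangent flow at $(p,0)$ is unique. For large $\tau$ and all
bounded Lipschitz functions $\phi$ on $\C^3$,
\[
\Big|\int\phi\,d\mu_\tau-\int\phi(x)\,d\nu_\infty\Big|
\le\frac{C\|\phi\|_{C^{0,1}}}{\log\tau}.
\]
\end{theorem}

\begin{example}
The theorem applies to two planes of equal angle that meet along a line, and to
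every cone considered in \cite{Li}. It also applies to any union of planes with
distinct angles, in any position. This includes the cones asymptotic to the
translators of Joyce--Lee--Tsui \cite{JLT}, and the double plane asymptotic to
the Grim Reaper times $\R^2$. The order $1/\log\tau$ is the one found in
\cite{AV} for the opening of a cusp in curve shortening flow.
\end{example}

The theorem does not cover branch points, tangencies, triple points or higher
multiplicity within a single angle.

Let $\zeta$ be the restriction of $\iota_x\Ree\Omega$ to $S^5$. It has comass one,
and equals the area form exactly on special Legendrians of phase zero. The heart
of the proof is a static inequality for arbitrary cycles.

\begin{theorem}\label{thm:slice}
Let $\Lambda$ be a nodal special Legendrian of phase zero. There are
$b,\delta,C>0$ with the following property. If an integral two-cycle $\Gamma$ in
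$S^5$ is within flat distance $\delta$ of $\Lambda$, and
$\M(\Gamma)-\Gamma(\zeta)\le e^2$ with $0<e\le\delta$, then
\[
\M(\Gamma)-\M(\Lambda)\le Ce^{1+b}.
\]
\end{theorem}

\begin{remark*}
Apply this to a well-chosen radial slice of a special Lagrangian current. In the
notation of \cite{Li} one has $e^2\le CE$, and so $m\le CE^{(1+b)/2}$. This is the
inequality on which the uniqueness theorem of \cite{Li} rests, now without either
of its hypotheses.
\end{remark*}

\subsection{The main estimates}

Let $\F(\tau)$ be the Gaussian area of $M_\tau$ and $\Theta$ its limit. Let
$\eps(\tau)$ be the Gaussian $L^2$ norm of the velocity, up to a small correction.
For $\nu_\tau$ near $\nu_\infty$ we prove
\begin{equation}\label{eq:KL}
\F(\tau)-\Theta\le\frac{C\eps}{\log^2(1/\eps)} .
\end{equation}
This is an inequality of Kurdyka's type \cite{Kurdyka}, and it makes $\eps$
integrable in time. To obtain it, we compare $\F$ with the area of one spherical
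slice of $M_\tau$. We then cut the slice along short level curves of $\theta$.
Each resulting piece satisfies the hypothesis of Theorem~\ref{thm:slice} with $e$
only slightly larger than $\eps$.

\subsection{Proof sketch for the estimate on the link}

Near $\Lambda$ there is a finite-dimensional analytic family of Legendrians
$\Lambda_s$ containing all nearby special Legendrian immersions. Put
$\A(s)=\int_{\Lambda_s}\zeta$. Each double point opens into a Reeb chord of signed
length $\beta_j(s)$. Suppose that $\Gamma$ is close to $\Lambda_s$, with necks of
flux $a_j$ at these chords. We show that, up to smaller errors,
\begin{equation}\label{eq:sketch}
\Gamma(\zeta)=\A(s)+3\pi\sum a_j\beta_j-3\pi\sum a_j^2,\qquad
d\A+6\pi\sum a_j\,d\beta_j=O(e).
\end{equation}
On a neck, $\beta_j$ is about $2a_j\log(1/|a_j|)$. So there is a small symmetric
matrix $Q$ with $Q\beta=3\pi a$. The first two terms in the area are then the value
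of $\A+\langle Q\beta,\beta\rangle$, and the second formula bounds the
$s$-derivative of this function. It is analytic in $(s,Q)$, and its $Q$-derivative
has size $|\beta|^2$. The \L{}ojasiewicz inequality therefore bounds it, minus
$\A(0)$, by $(e+|\beta|^2)^{1/\vartheta}$ with $\vartheta<1$. The unwanted term
$|\beta|^{2/\vartheta}$ is absorbed by $-3\pi\sum a_j^2$. This sign replaces both
integrability and the cactus condition.

Several ideas come from \cite{Li}: the chord lengths, the pairing of fluxes by
quadratic moment maps, the first variation test that controls the height, and the
use of extra variables in the gradient inequality. The coupling of $\theta$ with
the Liouville form in Lemma~\ref{lem:flux} is a quantitative form of an argument
of Neves \cite{Neves1}. Lemma~\ref{lem:select} is a selection principle in the
manner of \cite{CiLe}.

\section{Background}

We use freely the compactness, slicing, constancy and isoperimetric theorems for
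integral currents \cite{Federer}. We also use the monotonicity formula,
isoperimetric inequality and regularity theorem for varifolds of bounded mean
curvature \cite{Allard}. The \L{}ojasiewicz inequality \cite{Loj} states that an
analytic function with $f(0)=0$ satisfies $|f|^\vartheta\le C|df|$ near $0$, for
some $\vartheta\in(1/2,1)$. The Michael--Simon inequality \cite{MS} states that
$\|f\|_{L^{3/2}}\le C\int(|\nabla f|+|H|f)$ for compactly supported $f\ge0$ on an
immersed three-manifold in Euclidean space.

\subsection{The rescaled flow and the monotonicity formula}\label{sec:flow}

After a parabolic rescaling, assume that \eqref{eq:hyp} holds in $B_2(p)$, and
that this ball lies in a normal chart. Put $\ell=e^{-\tau/2}$. Let
$M_\tau\subset\C^3$ be $L_t\cap B_2(p)$ in normal coordinates dilated by
$\ell^{-1}$, with the rescaled ambient structure. Write $r=|x|$. The metric, its
$\tau$-derivative, $J$, $\Omega$ and $\nabla x$ differ from their flat values by
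$O(\ell^2r^2)$.

Fix a smooth cutoff $\chi_0\ge0$, equal to $1$ on $[0,1]$ and to $0$ on
$[3/2,\infty)$. Set
\begin{gather*}
\rho_0=(4\pi)^{-3/2}e^{-r^2/4},\qquad \rho=\rho_0\,\chi_0(\ell r),\qquad
\mu_\tau=\rho\vol_{M_\tau},\qquad \F=\int_{M_\tau}\rho,\\
W=H+\tfrac12x^\perp,\qquad \eps^2=\int_{M_\tau}|W|^2\rho+\ell^2 .
\end{gather*}
The normal velocity is $W$, and $H=J\nabla\theta$. Along the normal motion,
$\partial_\tau\theta=\rho_0^{-1}\Div(\rho_0\nabla\theta)$. For smooth $\phi(x)$ and
$\chi(\theta)$, differentiating under the integral gives
\begin{equation}\label{eq:evolution}
\frac d{d\tau}\int\phi\chi\rho
=\int\big(\chi\,d\phi(W)-\phi\chi|W|^2-\phi\chi''|H|^2
-\chi'\langle\nabla\phi,\nabla\theta\rangle\big)\rho+\mathcal R .
\end{equation}
The term $\mathcal R$ comes from the metric and the cutoff. Since
$\chi_0'^2\le C\chi_0$, we have
$|\mathcal R|\le C\ell\sup|\phi|\,(\eps\sup|\chi|+\|H\|_{L^2(\rho)}\sup|\chi'|)$.
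Taking $\phi=\chi=1$ gives a form of Huisken's monotonicity formula \cite{Huisken}:
for a suitable $C_1$ and $\Theta=\lim\F$,
\begin{equation}\label{eq:mono}
m:=\F+C_1\ell^2-\Theta>0,\qquad m'\le-\eps^2/2 .
\end{equation}

\subsection{Contact geometry}

On $S^5\subset\C^3$ put $\lambda=\iota_x\omega$ and $\zeta+i\zeta'=\iota_x\Omega$.
Then $d\zeta=-3\lambda\wedge\zeta'$ and $d\zeta'=3\lambda\wedge\zeta$. For an
oriented tangent two-plane $\xi$, define its \emph{defect}
\[
q(\xi)=(1-\zeta(\xi))^{1/2}.
\]
It is a Lipschitz function of $\xi$, being the square root of a nonnegative smooth
function. The three-plane $\Pi=x\wedge\xi$ satisfies
$|\Omega(\Pi)|^2+|\omega|_\Pi|^2=1$ \cite{HL}. Hence, for $\Xi$ tangent to $S^5$,
\begin{equation}\label{eq:defect}
|\omega|_\Pi|+|\lambda|_\xi|+|\zeta'(\xi)|\le Cq,\qquad
|d\zeta(\Xi,\xi)|\le Cq|\Xi| .
\end{equation}

A unit vector $v$ gives coordinates
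\[
x=wv+z,\qquad w=X+iY,\qquad z\in(\C v)^\perp,\qquad \Omega=dw\wedge\Omega' .
\]
By \eqref{eq:defect}, the component of $v$ normal to $\Pi$ has length at most
$|Y|+|\nabla Y|+Cq$, where $\nabla$ is the gradient along $\xi$. Also
$\langle z,x\rangle=|z|^2$. So the component of $z$ normal to $\xi$ in $\R^6$
satisfies
\begin{equation}\label{eq:zperp}
|z^\perp|\le C(|Y|+|\nabla Y|+q+|z|^2).
\end{equation}

\subsection{Short level curves}

Write $\zeta_c=\iota_x\Ree(e^{-ic}\Omega)$, and let $|U|$ denote area.

\begin{lemma}\label{lem:iso}
There is $c_0>0$ such that a compact oriented immersed surface $U\subset S^5$ with
$|U|\le c_0$ and boundary length $l$ satisfies, for every $c\in\R$,
\[
|U|\le Cl^2+C\int_U\big(\tfrac12-\zeta_c(\vec U)\big)_+ .
\]
\end{lemma}

\begin{proof}
We may assume $l\le1$. Fill $\partial U$ by a current of mass at most $Cl^2$ in
the unit ball. Fill the resulting cycle by a current of mass at most
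$C(|U|+l^2)^{3/2}$. Stokes' formula gives
$\int_U\zeta_c\le Cl^2+C|U|^{3/2}$, and we absorb the last term.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $\sigma$ be a Lipschitz function on a surface or an integral two-current. Let
$l(s)$ be the length of $\{\sigma=s\}$ and $n(s)$ the area of $\{|\sigma|<s\}$.
Let $\gamma>0$ and $0<\delta\le1$. Suppose that $n(1)\le1$ and, for almost all
$s\in(0,1)$,
\[
n(s)\le C\big((l(s)+l(-s))^2+\delta^2\big),\qquad
\int_{|\sigma|<1}|\nabla\sigma|^2\le C\delta^\gamma .
\]
Then $l(s)\le C_\gamma\delta$ for a set of $s\in(-1,1)$ of positive measure.
\end{lemma}

\begin{proof}
Put $n_k=n(2^{-k})$. By the coarea formula and Cauchy--Schwarz,
$(l(s)+l(-s))^2\le C_kn_k\delta^\gamma$ for a positive measure set of
$s\in(2^{-k-1},2^{-k})$. Thus $n_{k+1}\le C_k(n_k\delta^\gamma+\delta^2)$. After
$\lceil2/\gamma\rceil$ steps we have $n_k\le C\delta^2$, and the claim follows.
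\end{proof}

\subsection{The finite-dimensional family}\label{sec:family}

Let $F:\Sigma\to S^5$ parametrize a nodal link $\Lambda$ of phase zero; it is real
analytic. The Legendrian neighbourhood theorem gives an analytic local
diffeomorphism $\Psi$ from a neighbourhood of the zero section of
$\R\times T^*\Sigma$ to $S^5$, extending $F$, with
\[
\Psi^*\lambda=2(du-\alpha).
\]
For a function $u$, let $P(u)$ be the pullback of $\zeta'$ to the Legendrian graph
$\Psi(u,du)$. The first variation of $\int\zeta$ over this graph, in a direction
$h$, is $-6\int hP(u)$. So the linearization of $P$ is formally self-adjoint.
Wherever the graph is special Legendrian, the linearization is $(\Delta+6)\vol$ in
the induced metric.

Let $K=\ker(\Delta_\Sigma+6)$. Choose a smooth $\psi_0\ge0$ that vanishes near the
preimages of the double points and is nonzero somewhere on each component. Put
$\OO=\psi_0K\vol_\Sigma$. By unique continuation, integration pairs $\OO$
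perfectly with $K$. We write $h\perp\OO$ if $h$ integrates to zero against $\OO$.
The analytic implicit function theorem gives, for small $s\in K$, functions $u_s$
with
\[
u_s-s\perp\OO,\qquad P(u_s)=\kappa(s)\in\OO .
\]
Let $F_s=\Psi(u_s,du_s)$, with image $\Lambda_s$, and let $L_s$ be the
linearization of $P$ at $u_s$. The map $(h,\kappa)\mapsto L_sh+\kappa$ is an
isomorphism from $\{h\in H^1:h\perp\OO\}\times\OO$ to $H^{-1}$, with uniformly
bounded inverse. The function $\A(s)=\int F_s^*\zeta$ is analytic. A derivative $h$
of $u_s$ with respect to $s$ satisfies
\begin{equation}\label{eq:dA}
L_sh\in\OO,\qquad d\A[h]=-6\int h\kappa .
\end{equation}

Near the double points, $\Lambda_s$ is exactly special Legendrian. There $u_s$ is
analytic jointly in $s$ and the point, by elliptic regularity \cite{Morrey} applied
with complex $s$. At the $j$th double point, the Hopf projections of the two
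branches meet transversely in $\mathbb{CP}^2$. This defines \emph{punctures}
$p_{j\pm}(s)\in\Sigma$ and an analytic function $\beta_j(s)$ with $\beta_j(0)=0$, by
\[
x_{j\pm}=F_s(p_{j\pm}),\qquad x_{j+}=e^{i\beta_j}x_{j-}.
\]
The number $\beta_j$ is the integral of $\lambda$ over a Reeb chord. Since $d\lambda$
annihilates the Reeb field, its variation consists of the endpoint terms:
\begin{equation}\label{eq:dbeta}
d\beta_j[h]=2\big(h(p_{j+})-h(p_{j-})\big).
\end{equation}

For each subset of the double points, let $\beta$ be the corresponding vector of
chord lengths. Apply the \L{}ojasiewicz inequality to
\[
f(s,Q)=\A(s)-\A(0)+\langle Q\beta(s),\beta(s)\rangle,\qquad Q\text{ symmetric}.
\]
We obtain one $\vartheta\in(1/2,1)$ such that, for every subset and all small
$(s,Q)$,
\begin{equation}\label{eq:loj}
|f|^\vartheta\le C\big(|d_sf|+|\beta|^2\big).
\end{equation}
We fix $\eta=(1-\vartheta)/100$.

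\section{Graphical extension and the shape of the ends}

This section and the next prove Theorem~\ref{thm:slice}. Take any sequence of
cycles $\Gamma\to\Lambda$ and positive numbers $e\to0$ with
$\M(\Gamma)-\Gamma(\zeta)\le e^2$. It suffices to prove the inequality along a
subsequence, with $b$ depending only on $\vartheta$. We suppress the index, and all
statements concern late terms of the sequence.

\subsection{Reduction to bounded mean curvature}

\begin{lemma}\label{lem:select}
There are integral cycles $T$ converging to $\Lambda$ as currents and varifolds,
with
\[
\int q^2\,d\|T\|\le Ce^2,\qquad |T(\zeta)-\Gamma(\zeta)|\le Ce^2 .
\]
The mean curvature of $T$ in $S^5$ is given by
$\langle H,\Xi\rangle=-d(c\zeta+\omega')(\Xi,\vec T)$, where $1/2\le c\le3/2$ and
$\|\omega'\|_{C^3}\le Ce$. In particular $|H|\le C(q+e)$.
\end{lemma}

\begin{proof}
Choose smooth two-forms $\omega_i$ with dense span and
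$\|\omega_i\|_{C^3}\le2^{-i}$. Among integral cycles, minimize
\[
\big(\M(T)-T(\zeta)\big)+\tfrac12\big(e^4+(T-\Gamma)(\zeta)^2\big)^{1/2}
+\sum_i(T-\Gamma)(\omega_i)^2 .
\]
The three terms are nonnegative, and the first two control the mass. So a
minimizer exists, and its value is at most the value $\frac32e^2$ allowed by
$T=\Gamma$. This gives the two estimates, weak convergence and convergence of
mass, hence varifold convergence. The Euler--Lagrange equation is the formula for
$H$, and \eqref{eq:defect} gives the bound.
\end{proof}

Since $\M(\Gamma)\le T(\zeta)+Ce^2$, it remains to bound $T(\zeta)-\A(0)$ from
above.

\subsection{Graphical extension}

By Allard's theorem and Schauder estimates, $T$ is a small $C^2$ graph in the chart
$\Psi$ on compact sets away from the double points. Choose $s\in K$ so that this
graph is
\[
\Psi(u_s+u,\,du_s+\alpha),\qquad u\perp\OO ,
\]
and put $V=(u,\alpha)$. Then $s\to0$. We give $\Sigma$ the metric induced by $F_s$
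and index the punctures by $l$. In this section and the next, $r$ is the distance
to the nearest puncture, truncated at $1$. Define
\begin{gather*}
D_0^2=\int\dist(x,\Lambda_s)^2\,d\|T\|,\qquad D=\max\{D_0,\ e^{1/(1+13\eta)}\},\\
r_0=K_0D^{1/2},\qquad r_1=D^{1/2-13\eta},\qquad D_1=D^{1+4\eta},
\end{gather*}
where $K_0$ is a large constant. Thus $D\to0$, and we shall often use
\begin{equation}\label{eq:sizes}
e\le D^{1+13\eta},\qquad r_1^3+Dr_1+D^2r_1^{-2}\le CD_1,\qquad
D^{1-\eta}\le r_1^2,\qquad r_1^6\le D^{2+3\eta}.
\end{equation}

\begin{lemma}\label{lem:graph}
For large $K_0$, the graph extends over $\{r\ge r_0\}$, and the rest of $T$ lies
within $Cr_0$ of the points $x_l$. On the graph,
\begin{equation}\label{eq:pointwise}
r|V|+r^2|\nabla V|+r^3|\nabla^2V|\le CD,\qquad \|V\|_{L^2}+|\kappa|\le CD .
\end{equation}
\end{lemma}

\begin{proof}
The lower density bound gives $\dist(x,\Lambda_s)\le CD^{1/2}$ on the support of
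$T$. A point of $\Lambda_s$ near a puncture is at distance at least $r/C$ from the
other branch. So over $\{r>r_0/4\}$ the support lies in disjoint tubes of relative
thickness $C/K_0$. By the constancy theorem, $T$ projects with degree one.

Rescale by $r^{-1}$ about a point with $r\ge r_0/2$. The mass stays bounded by
monotonicity, and the integral of $q^2$ is at most $Ce^2/r^2\to0$. For large $K_0$
the rescaled current is therefore close to a multiplicity-one plane, both weakly
and in mass. Allard's theorem gives the graph. On it, $|V|$ is comparable to the
distance from $\Lambda_s$, so $\|V\|_{L^2}\le CD$.

Both $T$ and $\Lambda_s$ solve the system
$\langle H,\Xi\rangle=-c\,d\zeta(\Xi,\cdot)$, with errors $O(e)$ and $O(|\kappa|)$
in $C^1$. Interior estimates for their difference give the pointwise bound with
$D+|\kappa|$ in place of $D$.

Now pull back $\lambda$ and $\zeta'$ to the graph and use \eqref{eq:defect}:
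\begin{equation}\label{eq:graph-equation}
du-\alpha=O(q),\qquad
\kappa+L_su+N_s(\alpha-du)=O(q+|V|^2+|\nabla V|^2).
\end{equation}
Here $N_s$ is a first-order linear operator with uniformly smooth coefficients.
Testing against $\psi_0K$ gives $|\kappa|\le CD+C(D+|\kappa|)^2$. Hence
$|\kappa|\le CD$.
\end{proof}

By \eqref{eq:graph-equation}, $u$ has $H^1$ norm at most $CD$. Extend it to the
discs $\{r<r_0\}$ by inversion, keeping this bound. For $g\in H^1(\Sigma)$ that is
$C^1$ on $\{r\le2r_0\}$, we have
\begin{equation}\label{eq:master}
|\langle L_su+\kappa,g\rangle|\le C\Big(e\|g\|_{H^1}
+D\sup_{r\le2r_0}(|g|+r_0|dg|)+D^2\int_{r>r_0}|g|\,r^{-4}\Big).
\end{equation}
To see this, split $g$ by a cutoff between $r_0$ and $2r_0$. Use
\eqref{eq:graph-equation} and \eqref{eq:pointwise} on the outer part, and
$\|u\|_{H^1}\le CD$ on the inner part.

We shall also use a standard fact in dimension two. The mean of $|g|$ on an annulus
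$\{t<r<2t\}$ is at most $C\log^{1/2}(1/t)\|g\|_{H^1}$.

\subsection{The logarithmic coefficients}

For a trace-free Hermitian matrix $A$, put $h_A=\langle Ax,x\rangle$. The field
$JAx$ generates a subgroup of $SU(3)$, so $L_sh_A=0$ near the punctures. Fix cutoffs
$\chi_l$, equal to $1$ near $p_l$, whose supports are disjoint discs away from the
support of $\psi_0$. Define the fluxes
\[
\Phi_l(A)=\int u\,L_s(\chi_lh_A),\qquad a_l=\frac1{2\pi}\Phi_l(A_l),\qquad
A_l=\tfrac32\big(x_lx_l^*-\tfrac13I\big).
\]
The matrix $A_l$ is the same for the two punctures of a double point, and
$h_{A_l}=1+O(r^2)$ near both. Put $|a|^2=\sum_la_l^2$, so that $|a|\le CD$.

Let $G\perp\OO$ solve $L_sG-2\pi\sum a_l\delta_{p_l}\in\OO$. Near $p_l$ the
difference $G-a_l\log r$ is $O(|a|)$ in $C^1$, and its Hessian is $O(|a|/r)$.

\begin{lemma}\label{lem:green}
We have $\|u-G\|_{H^1(r>r_1/2)}\le CD^{1+12\eta}$.
\end{lemma}

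\begin{proof}
Let $\varphi\in H^{-1}$ have norm one and support in $\{r\ge r_1/2\}$. Solve
$L_sh-\varphi\in\OO$ with $h\perp\OO$. Then $\|h\|_{H^1}\le C$. Interior estimates
give $|dh|\le C/r_1$ for $r\le r_1/4$, and $|h(p_l)|\le C\log^{1/2}(1/D)$. Put
$g=h-\sum h(p_l)\chi_lh_{A_l}$. Since $u$, $G$ and $h$ are orthogonal to $\OO$,
\[
\langle u-G,\varphi\rangle=\langle L_su+\kappa,h\rangle-2\pi\sum a_lh(p_l)
=\langle L_su+\kappa,g\rangle .
\]
For $r\le r_1/4$ we have $|g|\le Cr/r_1$ and $|dg|\le C/r_1$. By \eqref{eq:master},
the right-hand side is bounded by
\[
C\big(e+D^2r_1^{-2}\big)\log^{1/2}(1/D)+CDr_0/r_1+CD^2/(r_0r_1)\le CD^{1+12\eta}.
\qedhere
\]
\end{proof}

Rescale the annulus $\{r_1/2<r<4r_1\}$ to unit size. There $r_1(\alpha-dG)$ has
$L^2$ norm $O(D^{1+12\eta})$ and $C^2$ norm $O(D)$. By interpolation its $C^1$ norm
is $O(D_1)$. Now choose $r_2\in[r_1,2r_1]$ by Fubini's theorem. On each circle
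$r=r_2$, with $u_l$ the mean of $u$, we obtain
\begin{equation}\label{eq:circle}
\begin{gathered}
|u-u_l|+r_2|\alpha-a_l\,d\log r|+r_2^2|\nabla(\alpha-a_l\,d\log r)|\le CD_1,\\
\oint\big(|du-a_l\,d\log r|+q\big)\le CD_1,\qquad
u_l=a_l\log r_2+O(|a|+D_1).
\end{gathered}
\end{equation}

Parametrize this circle by the polar angle $\phi$. Let $\gamma_t(\phi)$,
$0\le t\le1$, be its image under the graph of $tV$. So $\gamma_0$ lies on
$\Lambda_s$ and $\gamma_1$ on $T$. Let $\Pi_l$ be the tangent plane of $\Lambda_s$ at
$x_l$, and let $\mathbf e(\phi)\in\Pi_l$ be the unit vector at angle $\phi$.

\begin{lemma}\label{lem:ends}
Let $x_l=e^{i\beta_l}v$ with $|\beta_l|\le D^{1-\eta}$. In the coordinates given by
$v$,
\begin{align}
Y(\gamma_t)&=\beta_l+t(2u_l-a_l)+O(D_1),\label{eq:Y}\\
z(\gamma_t)&=r_2\mathbf e+t(a_l/r_2)J\mathbf e+t\,\mathbf k+O(D_1/r_2).\label{eq:z}
\end{align}
Here $\mathbf k(\phi)\in\Pi_l$ is $O(D/r_2)$ in $C^1$, and \eqref{eq:z} may be
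differentiated once in $t$ or $\phi$. If $\nu$ is the conormal of $T$ along
$\gamma_1$ in the direction of increasing $r$, then
\begin{equation}\label{eq:dY}
\int_{\gamma_1}|\partial_\nu Y-2a_l/r_2|\le CD_1 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\Psi^*\lambda=2(du-\alpha)$, the graph of $tV$ is displaced from $\Lambda_s$
by
\[
t\big(2uJx+J\alpha^\sharp+\mathbf k'\big)+O(|V|^2),
\]
where $\mathbf k'$ is tangent to $\Lambda_s$ and linear in $V$. On $\Lambda_s$ we
have $z=r\mathbf e+O(r^2)$ and $X=1-r^2/2+O(r^3+\beta_l^2)$. The Legendrian
condition gives $Y=\sin\beta_l+O(r^3+|\beta_l|r^2)$. These expansions may be
differentiated.

The $z$-component of the displacement gives \eqref{eq:z}. Its $Y$-component is
\[
t\big(2uX+\alpha(\nabla X)+dY(\mathbf k')\big)+O(|V|^2).
\]
By \eqref{eq:circle}, $\alpha(\nabla X)=-a_l+O(D_1)$, with derivative $O(D_1/r_2)$.
By \eqref{eq:pointwise} and \eqref{eq:sizes}, the last two terms are $O(D_1)$ with
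derivative $O(D_1/r_2)$. This gives \eqref{eq:Y}, and $dY=2\,du+O(D_1/r_2)$ on the
graph. The metric of the graph differs from that of $\Lambda_s$ by $O(D/r_2^2)$, so
\eqref{eq:dY} follows from \eqref{eq:circle}.
\end{proof}

\subsection{Cutting at the long chords}

Remove from $T$ the graph over $\{r>r_2\}$. At the $j$th double point there remains
a current $T_j$, supported within $Cr_1$ of $\{x_{j+},x_{j-}\}$. By monotonicity its
mass is at most $Cr_1^2$. Call the chord \emph{short} if $|\beta_j|\le D^{1-\eta}$,
and \emph{long} otherwise.

\begin{lemma}\label{lem:long}
At a long chord, $T_j$ is the sum of its restrictions $U_+$ and $U_-$ to two disjoint
sets. Each $U_\pm$ is supported within $Cr_1$ of $x_{j\pm}$. Its boundary is the
corresponding circle $\gamma_1$ plus a current of mass at most $CD^3$.
\end{lemma}

\begin{proof}
If $|\beta_j|/r_1$ is large, then $T_j$ lies in two disjoint balls. So assume
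$|\beta_j|\le Cr_1$. Use the coordinates given by the midpoint $v$ of the chord, and
put $\sigma=8Y/\beta_j$. The function $Y$ is a linear combination of the functions
$X,Y$ given by $x_{j\pm}$. Lemma~\ref{lem:ends} with $\beta_l=0$ therefore shows that
$\pm\sigma\ge2$ on the two circles, and that $\int|\partial_\nu Y|\le CD$ on both.

On $T$ we have, weakly,
\begin{equation}\label{eq:laplace}
\Delta Y+2Y=\langle H,Jv\rangle .
\end{equation}
Test this on $T_j$ with smooth approximations to the truncation of $\sigma$ to
$[-1,1]$. We obtain
\[
|\beta_j|\int_{|\sigma|<1}|\nabla\sigma|^2\le C(D+r_1^3+e)\le CD .
\]
So the integral is at most $CD^\eta$. The isoperimetric inequality for $T$ allows us
to apply Lemma~\ref{lem:cut} with $\delta=D^3$. Cut $T_j$ along the resulting level
set.
\end{proof}

A \emph{piece} is one of the following.
\begin{itemize}
\item The current $T_j$ at a short chord. It has two ends, and its centre $v$ is the
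midpoint of the chord. Thus $\beta_l=\pm\beta_j/2$ in Lemma~\ref{lem:ends}.
\item One of the currents $U_\pm$ at a long chord. It has one end, its centre is
$v=x_{j\pm}$, and $\beta_l=0$.
\end{itemize}
On each piece we use the coordinates given by its centre. The Stokes and first
variation formulas hold on a piece, with the usual boundary terms on its circles and
an error $O(D^3)$ from the cut.

\section{The gluing obstruction}

From now on $\beta=(\beta_j)$ lists only the short chords. For these we put
$a_j=a_{j+}$, and we write $a\cdot\beta=\sum a_j\beta_j$.

\subsection{Flux balance}

\begin{proposition}\label{prop:balance}
For each piece, the sum of $a_l$ over its ends is $O(e+D^2)$. Moreover,
\begin{equation}\label{eq:balance}
\Big|d\A+6\pi\sum_{j\text{ short}}a_j\,d\beta_j\Big|\le C\big(e+D^2\log(1/D)\big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: conservation of flux.} Let $|A|\le C$ and put
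$\sigma_A=\iota_{JAx}\zeta$. Since $SU(3)$ preserves $\zeta$,
\[
d\sigma_A=-\iota_{JAx}d\zeta=3\big(h_A\zeta'-\lambda\wedge\iota_{JAx}\zeta'\big).
\]
On $T$ this form is $O(q)$. Let $I_l$ be the integral of $d\chi_l\wedge\sigma_A$ over
the graph. Apply Stokes' formula to a piece together with the adjacent graphs. It
shows that the sum of $I_l$ over the ends of the piece is $O(e+D^3)$.

To compute $I_l$, take a fixed cutoff $\psi$ that is $1$ on the support of $d\chi_l$
and $0$ near $p_l$. Replace $V$ by $(\psi u,\psi\alpha+u\,d\psi)$. This does not
change $I_l$. The new graph extends over the whole disc and has $C^1$ norm $O(D)$.
The pullback of $\lambda$ to it is $2\psi(du-\alpha)$. Stokes' formula and the
expansion of $\zeta'$ used in \eqref{eq:graph-equation} give
\[
I_l=-\int\chi_l\,d\sigma_A=-3\int\chi_lh_A\,L_s(\psi u)+O(e+D^2)
=-3\Phi_l(A)+O(e+D^2).
\]
Hence, for every piece,
\begin{equation}\label{eq:noether}
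\sum_{\text{ends }l}\Phi_l(A)=O(e+D^2).
\end{equation}
Taking $A=A_l$ proves the first assertion.

\smallskip\noindent\emph{Step 2: test with a deformation.} Let $h$ be a derivative of
$u_s$ in a unit direction. At each double point, transversality gives a bounded
matrix $B_{j-}$ such that $h_{B_{j-}}$ has the same differential as $h$ at both
punctures, and the same value at $p_{j-}$. Put
\[
B_{j+}=B_{j-}+\big(h(p_{j+})-h(p_{j-})\big)A_{j+}.
\]
Then $g=h-\sum\chi_lh_{B_l}$ vanishes to second order at every puncture. By
\eqref{eq:master}, $\langle L_su+\kappa,g\rangle=O(e+D^2\log(1/D))$. Also
$\langle L_su,h\rangle=0$, by \eqref{eq:dA} and $u\perp\OO$. So, up to the same
error,
\[
\int h\kappa=\sum_l\Phi_l(B_l)=2\pi\sum_{j\text{ short}}a_j\big(h(p_{j+})-h(p_{j-})\big),
\]
where the last step uses \eqref{eq:noether}. Now apply \eqref{eq:dA} and
\eqref{eq:dbeta}.
\end{proof}

In particular,
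\begin{equation}\label{eq:abeta}
\sum_la_l\beta_l=a\cdot\beta+O(D^{2+3\eta}).
\end{equation}

\subsection{The size of the necks}

\begin{proposition}\label{prop:size}
On each piece $U$ we have $\int_UY^2\le Cr_1^6$. Moreover,
\begin{equation}\label{eq:size}
D_0^2+|a|^2\log(1/D)\le C\,a\cdot\beta+CD^{2+3\eta}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the energy of $Y$.} On $U$ we have $|z|+|\nabla X|\le Cr_1$. Thus
$\Div_Tz=2-|\nabla X|^2-|\nabla Y|^2\ge1/2$. The mean curvature of $T$ in $\R^6$ is
bounded, and $|Y|\le CD^{1-\eta}$ on the boundary circles. The first variation with
the field $Y^2z$ therefore gives
\[
\int_UY^2\le Cr_1^2\Big(\int_U|\nabla Y|^2+D^{2-2\eta}\Big).
\]
Multiply \eqref{eq:laplace} by $Y$ and integrate, using \eqref{eq:Y} and
\eqref{eq:dY}:
\[
\int_U|\nabla Y|^2=4\pi\sum_{\text{ends}}a_l(\beta_l+2u_l-a_l)
+O\Big(D^{2+3\eta}+\int_UY^2+e^2\Big).
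\]
Together these give $\int_U|\nabla Y|^2\le CD^{2-\eta}$ and $\int_UY^2\le Cr_1^6$. Sum
over the pieces and insert the value of $u_l$ from \eqref{eq:circle}. With
\eqref{eq:abeta} this gives
\[
\sum_U\int_U|\nabla Y|^2+8\pi|a|^2\log(1/r_2)=4\pi\,a\cdot\beta+O(|a|^2+D^{2+3\eta}).
\]
The term $O(|a|^2)$ is absorbed on the left.

\smallskip\noindent\emph{Step 2: the height.} By Lemma~\ref{lem:green} and
\eqref{eq:graph-equation}, the graph over $\{r>r_2\}$ contributes at most
$C|a|^2\log(1/D)+CD^{2+3\eta}$ to $D_0^2$.

On a piece, let $d_l(z)$ be the distance from $z$ to $\Pi_l$. Put $k=d_l^2$ if there
is one end, and $k=d_+^2d_-^2/|z|^2$ if there are two. This $C^1$ function is
homogeneous of degree two and comparable to $\min d_l^2$, and $|dk|\le C\sqrt k$.
Hence
\[
\Div_T(kz)=k\Div_Tz+2k-dk(z^\perp)\ge2k-C|z^\perp|^2 .
\]
On the boundary circles, \eqref{eq:z} gives $k\le C(|a|+D_1)^2/r_2^2$. The first
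variation formula and \eqref{eq:zperp} now yield
\[
\int_Uk\le C\int_U|\nabla Y|^2+C|a|^2+CD^{2+3\eta}.
\]
Finally, $\dist(x,\Lambda_s)^2\le C(k+Y^2+r_1^4)$ on $U$. Combining these bounds with
Step~1 proves \eqref{eq:size}.
\end{proof}

\subsection{The second-order term in the area}

\begin{proposition}\label{prop:area}
We have
\[
T(\zeta)=\A(s)+3\pi\,a\cdot\beta-\frac{3\pi}2|a|^2+O\big(D^{2+3\eta}+eD^{1/2}\big).
\]
\end{proposition}

Recall that $|a|^2$ counts both ends of each neck, so this agrees with
\eqref{eq:sketch}.

\begin{proof}
Let $\mathcal W$ be the three-chain swept out by the graphs of $tV$ over
$\{r>r_2\}$. Let $\mathcal C_l$ be the cylinder $(t,\phi)\mapsto\gamma_t(\phi)$, so that
$\partial\mathcal C_l=\gamma_1-\gamma_0$. Let $\mathcal D_l$ be the disc $\{r<r_2\}$ of
$\Lambda_s$ at $p_l$. Then
\[
T-\Lambda_s=\partial\mathcal W+\sum_UZ_U,\qquad
Z_U=U-\sum_{\text{ends}}(\mathcal D_l+\mathcal C_l),\qquad \M(\partial Z_U)\le CD^3 .
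\]

\smallskip\noindent\emph{Step 1: the graphical region.} Along the homotopy, $\lambda$
takes the value $2u$ on the velocity, and restricts to $2t(du-\alpha)=O(q)$ on the
graph of $tV$. By Taylor's formula, $\zeta'$ restricts to
$(1-t)\kappa+O(q+|V|^2+|\nabla V|^2)$. Since $d\zeta=-3\lambda\wedge\zeta'$ and
$\int u\kappa=0$,
\[
|\mathcal W(d\zeta)|\le C\int_{r>r_2}\big(q|V|+|u|D^2r^{-4}\big)
\le CeD+CD^3r_1^{-2}\log^{1/2}(1/D)\le CD^{2+3\eta}.
\]

\smallskip\noindent\emph{Step 2: a scaling identity on each piece.} Consider the
holomorphic vector field
\[
E=z\,\partial_z+2(w-1)\partial_w .
\]
It satisfies $d\iota_E\Omega=4\Omega$, whereas $d\iota_x\Omega=3\Omega$. On $S^5$ we
have $\langle E,x\rangle=|w-1|^2$ and $\lambda(E)=2Y$. Let $E^S$ be the part of $E$
tangent to $S^5$. Stokes' formula in $\C^3$ gives
\[
Z_U(\zeta)=\tfrac34Z_U(\iota_E\Ree\Omega)+O(D^3)
=\tfrac14Z_U(\iota_{E^S}d\zeta)+\tfrac34Z_U(|w-1|^2\zeta)+O(D^3).
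\]
Since $|w-1|^2\le Y^2+Cr_1^4$, the term containing $|w-1|^2$ is $O(r_1^6)$ by
Proposition~\ref{prop:size} and \eqref{eq:Y}. The form $\iota_{E^S}d\zeta$ vanishes on
$\mathcal D_l$. On $U$ it is $O(qr_1)$, with integral $O(er_1^2)=O(eD^{1/2})$. So only
the cylinders contribute.

\smallskip\noindent\emph{Step 3: the cylinders.} Write $\dot\gamma=\partial_t\gamma$ and
$\gamma'=\partial_\phi\gamma$. Since $\iota_x\zeta'=0$,
\[
d\zeta(E^S,\dot\gamma,\gamma')=-3\big\{2Y\zeta'(\dot\gamma,\gamma')
-2u\,\zeta'(E,\gamma')+\lambda(\gamma')\zeta'(E,\dot\gamma)\big\}.
\]
The last term integrates to $O(D_1D)$ by \eqref{eq:circle}.

For the other two, use $\zeta'=\Imm(w\Omega'-dw\wedge\iota_z\Omega')$. On the cylinder
$w=1+O(r_2^2)$ and $|\dot\gamma|\le CD/r_2$. Also
$\Omega'(\mathbf e,\mathbf e')=e^{-i\beta_l}$. By \eqref{eq:z} and \eqref{eq:sizes},
\begin{align*}
\zeta'(\dot\gamma,\gamma')&=\Imm\Omega'(\dot z,z')+O(D_1)=a_l+O(D_1),\\
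\zeta'(E,\gamma')&=\Imm\Omega'(z,z')+O(D_1)=2ta_l+O(D_1).
\end{align*}
Insert \eqref{eq:Y}, and recall that $|Y|+|u|\le CD^{1-\eta}$. The terms containing
$u_l$ cancel:
\[
2Y\zeta'(\dot\gamma,\gamma')-2u\,\zeta'(E,\gamma')=2a_l\beta_l-2ta_l^2+O(D^{2+3\eta}).
\]
Thus $\mathcal C_l(\iota_{E^S}d\zeta)=-6\pi(2a_l\beta_l-a_l^2)+O(D^{2+3\eta})$. Each end
therefore contributes $3\pi a_l\beta_l-\frac{3\pi}2a_l^2$ to $Z_U(\zeta)$. Sum over the
ends and use \eqref{eq:abeta}.
\end{proof}

\subsection{Application of the gradient inequality}

\begin{proof}[Proof of Theorem~\ref{thm:slice}]
Suppose first that $D=e^{1/(1+13\eta)}$. We have $|d\A|\le C|\kappa|\le CD$. Apply
\eqref{eq:loj} with the empty subset, and then Proposition~\ref{prop:area}. This gives
\[
T(\zeta)-\A(0)\le C\big(D^{1/\vartheta}+D^{2-\eta}+eD^{1/2}\big).
\]
Each term is a power of $e$ with exponent greater than one, because
$\vartheta(1+13\eta)<1$.

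Otherwise $D=D_0$. Then \eqref{eq:size} becomes
$D^2+|a|^2\log(1/D)\le C|a||\beta|$. Since $|\beta|\le CD^{1-\eta}$, we get
\[
|a|\ge C^{-1}D^{1+\eta},\qquad |a|/|\beta|\to0 .
\]
Choose a symmetric matrix $Q$ with $Q\beta=3\pi(a_j)$ and $|Q|\le C|a|/|\beta|$. At the
point $(s,Q)$,
\[
f=\A(s)-\A(0)+3\pi\,a\cdot\beta,\qquad d_sf=d\A+6\pi\sum a_j\,d\beta_j .
\]
By \eqref{eq:loj} and \eqref{eq:balance},
\[
|f|\le C(e+D^{2-2\eta})^{1/\vartheta}\le Ce^{1/\vartheta}+CD^{2+3\eta}.
\]
Also $eD^{1/2}\le e^{6/5}+D^3$. Proposition~\ref{prop:area} now gives
\[
T(\zeta)-\A(0)\le C\big(e^{1/\vartheta}+e^{6/5}\big)+CD^{2+3\eta}-C^{-1}D^{2+2\eta}.
\]
The last two terms have negative sum for small $D$. In both cases we have the
required bound, with $b$ depending only on $\vartheta$.
\end{proof}

\section{From the flow to a slice}

We return to $M=M_\tau$, with $r=|x|$. We write $|\cdot|$ for volume or area counted
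with multiplicity.

\subsection{The flux of the Lagrangian angle}

\begin{lemma}\label{lem:flux}
For every finite union of intervals $S\subset\R$, of total length $|S|>0$,
\[
\int_{\theta\in S}\big(|H|^2+\tfrac14|x^\perp|^2\big)\rho\le\eps^2+C|S|\eps .
\]
In particular the integral over all of $M$ is at most $\eps^2+C\eps$.
\end{lemma}

\begin{proof}
The field $\mathbf b=-Jx^\perp=-(Jx)^T$ is tangent to $M$, and
$W=J(\nabla\theta+\mathbf b/2)$. From $H=J\nabla\theta$ we get
$\Div\mathbf b=-\langle\nabla\theta,x\rangle+O(\ell^2r^2)$. Hence
\[
\Div(\rho_0\mathbf b)=\rho_0\big(\langle JW,x\rangle+O(\ell^2r^2)\big).
\]
Choose a smooth $\chi$ with $\mathbf 1_S\le\chi'\le1$ and $|\chi|\le2|S|$. Multiply by
$\chi(\theta)\chi_0(\ell r)$ and integrate. By \eqref{eq:hyp} and Cauchy--Schwarz,
\[
\Big|\int\chi'(\theta)\langle\nabla\theta,\mathbf b\rangle\rho\Big|\le C|S|\eps .
\]
Now integrate $|W|^2=|H|^2+\langle\nabla\theta,\mathbf b\rangle+\frac14|x^\perp|^2$
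against $\chi'(\theta)\rho$.
\end{proof}

\begin{lemma}\label{lem:light}
There is $c_1>0$ with the following property. Let $1\le R\le1/(2\ell)$. Let $I$ be an
interval of length at most one, and $3I$ its concentric triple. If
$|\{\theta\in3I\}\cap B_{2R}|\le c_1$, then
\[
|\{\theta\in I\}\cap B_R|\le C\min\{E_I,E_I^{3/2}\},\qquad
E_I:=|I|^{-2}\int_{M\cap B_{2R}}|H|^2 .
\]
\end{lemma}

\begin{proof}
Embed a neighbourhood of $p$ isometrically in a Euclidean space. The Michael--Simon
inequality then holds on $M$ with $|H|+1$ in place of $|H|$. Take intervals $I_k$
decreasing geometrically from $3I$ to $2I$, and radii $R_k$ decreasing geometrically
from $2R$ to $3R/2$. Put $n_k=|\{\theta\in I_k\}\cap B_{R_k}|$. Apply the inequality to
a product of cutoffs in $\theta$ and $r$. Since $|\nabla\theta|=|H|$,
\[
n_{k+1}^{2/3}\le C2^k\big((n_kE_I)^{1/2}+n_k\big)\le C2^k\max\{n_k,E_I\}.
\]
If $c_1$ is small, then either $n_k\le E_I$ for some $k$, or $n_k\to0$. In both cases
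$|\{\theta\in2I\}\cap B_{3R/2}|\le E_I$. One more application, from $(2I,3R/2)$ to
$(I,R)$, gives the bound $CE_I^{3/2}$.
\end{proof}

\subsection{The Gaussian area and the area of a slice}

For a regular value $R_0\in[1,2]$ of $r$, let $\Gamma$ be the closed immersed surface
$R_0^{-1}\partial(M\cap B_{R_0})$ in the round $S^5$.

\begin{proposition}\label{prop:gauss}
If $\eps$ is small, then
\begin{equation}\label{eq:local}
\int_{M\cap B_4}\big(|H|^2+|x^\perp|^2\big)\le C\eps^{26/25},
\end{equation}
and for every regular value $R_0\in[1,2]$,
\begin{equation}\label{eq:gauss}
\F\le(1+C\ell^2)\frac{|\Gamma|}{4\pi}+\frac{C\eps}{\log^2(1/\eps)} .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a gain on a large ball.} Define $R$ by $e^{R^2}=\eps^{-1/25}$. We prove
\eqref{eq:local} on $B_R$. Cover the range of $\theta$ by intervals of length
$\eps^{2/25}$. At most $CR^3$ of them violate the hypothesis of
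Lemma~\ref{lem:light}. By Lemma~\ref{lem:flux}, these contribute at most
$Ce^{R^2/4}R^3\eps^{27/25}\le C\eps^{26/25}$.

For the other intervals, Lemma~\ref{lem:flux} gives
$E_I\le C\eps^{-4/25}e^{R^2}\eps=C\eps^{4/5}$. So their total volume in $B_R$ is at most
$C\eps^{6/5-2/25}=C\eps^{28/25}$. On this set use
$|H|^2+|x^\perp|^2\le2|W|^2+CR^2$.

\smallskip\noindent\emph{Step 2: a radial first variation.} Let $\psi(r)$ be the bounded
solution of
\[
3\psi+r\psi'=\rho_0-\frac{3}{4\pi R_0^3}\mathbf 1_{r<R_0}.
\]
For $r>R_0$ it equals
$-r^{-3}\int_r^\infty\rho_0(t)t^2\,dt=-2r^{-2}\rho_0(1+O(r^{-2}))$. It follows that
\[
|\psi|\le C\rho_0,\qquad |\psi'/r+\psi/2|\le C\rho_0/(1+r^4).
\]
Use the field $\chi_0(\ell r)\psi x$ in the first variation formula, and substitute
$H=W-x^\perp/2$:
\[
\F-\frac{3|M\cap B_{R_0}|}{4\pi R_0^3}
=\int\chi_0\Big(\Big(\frac{\psi'}r+\frac\psi2\Big)|x^\perp|^2
-\psi\langle W,x^\perp\rangle\Big)+O(\ell^2).
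\]
By Lemma~\ref{lem:flux}, the term containing $W$ is $O(\eps^{3/2})$. The other term is
$O(\eps^{26/25})$ on $B_R$ by Step~1, and $O(\eps R^{-4})$ outside $B_R$ by
Lemma~\ref{lem:flux}. So the right-hand side is $O(\eps/\log^2(1/\eps))$.

Finally, the divergence theorem and \eqref{eq:local} give
\[
3|M\cap B_{R_0}|\le(1+C\ell^2)R_0^3|\Gamma|+C\eps^{26/25}.\qedhere
\]
\end{proof}

\subsection{Separation of the angles}

\begin{proposition}\label{prop:KL}
Let $\nu_\infty$ be a nodal limit as in Theorem~\ref{thm:main}. Then \eqref{eq:KL} holds
whenever $\tau$ is large, $\eps$ is small, and $\nu_\tau$ is close to $\nu_\infty$.
\end{proposition}

\begin{proof}
Take any sequence $\tau\to\infty$ with $\eps\to0$ and $\nu_\tau\to\nu_\infty$. It suffices
to prove \eqref{eq:KL} along a subsequence. Call a \emph{sublink} any union of connected
components of the parametrizing surface of one $\Lambda_i$. There are finitely many
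sublinks, and each is nodal. Let $b\le1$ be an exponent for which
Theorem~\ref{thm:slice} holds for all of them, after rotation to phase zero. Choose
$0<\gamma<1/4$ with $(1-\gamma)(1+b)>1$, and put $\delta=\eps^{1-\gamma}$.

\smallskip\noindent\emph{Step 1: the angle concentrates near finitely many values.} By
Lemma~\ref{lem:flux}, every interval $I$ of length $O(\delta)$ satisfies
\begin{equation}\label{eq:window}
\int_{\{\theta\in I\}\cap B_4}\big(|H|^2+|x^\perp|^2\big)\le C\delta\eps .
\end{equation}
By the coarea formula, each interval of length $\delta$ contains a regular value whose
level set has area at most $C(\eps/\delta)^{1/2}$ in $B_4$. This area tends to zero. Call
such values \emph{good}.

Consider the region between two good values, and suppose that $\theta\to\theta_i$ in
measure on it. Along a subsequence it converges in $B_4$ to an integral cycle calibrated
by $\Ree(e^{-i\theta_i}\Omega)$, with no loss of mass. The mass measure of the limit is
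at most $\|\mathbf C_i\|$. By the constancy theorem, the limit is the cone over a sublink
of $\Lambda_i$. Any region between good values splits into finitely many regions of this
kind and regions of vanishing volume.

Hence, for good $c$, the possible limits of $|\{\theta<c\}\cap B_3|$ lie in a fixed finite
set $0=t_0<\dots<t_N$, where $t_N$ is the total limiting volume. Let $\xi_n$ be the least
number with $|\{\theta\le\xi_n\}\cap B_3|\ge(t_{n-1}+t_n)/2$. Choose good values on either
side of $\xi_n$ and within $\delta$ of it. Their sublevel volumes have limits at most
$t_{n-1}$ and at least $t_n$. Thus the part of $M\cap B_3$ on which $\theta$ is farther
than $\delta$ from every $\xi_n$ has volume tending to zero.

Let $I_k=[c_k^-,c_k^+]$ be the connected components of
$\bigcup[\xi_n-3\delta,\xi_n+3\delta]$. Let $S_k$ be the region between good values chosen
in $(c_k^-+\delta,c_k^-+2\delta)$ and $(c_k^+-2\delta,c_k^+-\delta)$. Along a subsequence,
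$S_k$ converges to the cone over a sublink $\Lambda'_k$ of phase $\lim c_k^-$. The regions
$S_k$ carry all the limiting volume, so $\sum\M(\Lambda'_k)=4\pi\Theta$.

\smallskip\noindent\emph{Step 2: choose the slice.} By the coarea formula and the slicing
theorem, we can choose $R_0$ with the following properties.
\begin{itemize}
\item The area of $\Gamma$ is bounded, and its area outside the regions $S_k$ tends to
zero.
\item The slice of $S_k$ converges to $\Lambda'_k$ in the flat norm.
\item The integral of $|H|^2+|x^\perp|^2$ is $O(\eps^{26/25})$ over $\Gamma$, and
$O(\delta\eps)$ over $\Gamma\cap\{\theta\in I_k\}$.
\end{itemize}
The three-plane spanned by $x$ and the tangent plane of $\Gamma$ is within
$C(|x^\perp|+\ell^2)$ of a flat Lagrangian plane of angle $\theta$. Since the defect is
Lipschitz, on $\Gamma$ we have
\begin{equation}\label{eq:slice-defect}
1-\zeta_c(\vec\Gamma)\le C\big(|x^\perp|^2+|\theta-c|^2+\ell^4\big).
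\end{equation}
Likewise $\zeta_c(\vec\Gamma)=\cos(\theta-c)+O(|x^\perp|+\ell^2)$. So
$(\frac12-\zeta_c(\vec\Gamma))_+\le C|x^\perp|^2$ wherever $|\theta-c|\le1/2$.

\smallskip\noindent\emph{Step 3: cut and close up.} Let $\sigma$ be the affine function of
$\theta$ that maps $[c_k^-,c_k^-+\delta]$ onto $[-1,1]$. Then
$\int_{|\sigma|<1}|\nabla\sigma|^2\le C\eps/\delta\le C\delta^\gamma$. Lemma~\ref{lem:iso}
supplies the other hypothesis of Lemma~\ref{lem:cut}. So this interval contains a regular
level of length at most $C\delta$ on $\Gamma$. The same holds for $[c_k^+-\delta,c_k^+]$.

Let $U_k$ be the part of $\Gamma$ between these two levels. Fill its boundary by a current
of mass $O(\delta^2)$ in $S^5$. We obtain cycles $\Gamma_k\to\Lambda'_k$. By
\eqref{eq:slice-defect} with $c=c_k^-$,
\[
\max\{|U_k|,\M(\Gamma_k)\}\le\Gamma_k(\zeta_c)+C\delta^2 .
\]
Rotate by $e^{-ic/3}$ and apply Theorem~\ref{thm:slice} with $e=C\delta$. This gives
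\[
|U_k|\le\M(\Lambda'_k)+C\delta^{1+b}.
\]

\smallskip\noindent\emph{Step 4: the remainder.} The set $U_0=\Gamma\setminus\bigcup U_k$
has area tending to zero and boundary length $O(\delta)$. Cut it along the levels
$\theta\in c+\frac12\mathbb Z$. By averaging in $c$, we can arrange that these levels have
total length at most
\[
C\int_{U_0}|\nabla\theta|\le C(|U_0|\eps^{26/25})^{1/2}.
\]
There are boundedly many parts, and Lemma~\ref{lem:iso} applies to each. Hence
$|U_0|\le C(\delta^2+\eps^{26/25})$.

Altogether, $|\Gamma|\le4\pi\Theta+C(\delta^{1+b}+\eps^{26/25})$. Both error terms are
powers of $\eps$ with exponent greater than one. Now \eqref{eq:gauss} gives \eqref{eq:KL}.
\end{proof}

\section{Uniqueness of the tangent flow}

\subsection{Summability of the velocity}

Fix a metric $\mathsf d$ for weak convergence of finite measures. By
Proposition~\ref{prop:KL} and \eqref{eq:mono}, there is $\delta_1>0$ such that
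\begin{equation}\label{eq:gradient}
\eps\ge C^{-1}m\log^2(1/m)
\end{equation}
for all large $\tau$ with $\mathsf d(\nu_\tau,\nu_\infty)\le\delta_1$. Indeed, $m\to0$, so
this is clear if $\eps\ge\sqrt m$. Otherwise $\log(1/\eps)\ge\frac12\log(1/m)$, and we use
\eqref{eq:KL} together with $\ell\le\eps$.

Combining \eqref{eq:gradient} with \eqref{eq:mono} gives
\[
\frac d{d\tau}\frac1{\log(1/m)}=\frac{m'}{m\log^2(1/m)}\le-C^{-1}\eps .
\]
So on any late interval $[\tau,\tau']$ where $\mathsf d\le\delta_1$,
\begin{equation}\label{eq:length}
\int_\tau^{\tau'}(\eps+\eps^2)\le\frac C{\log(1/m(\tau))}.
\end{equation}

\subsection{Proof of the main theorem}

Suppose that $\nu_\tau$ does not converge to $\nu_\infty$. By continuity, there are
$0<\delta_2\le\delta_1$ and intervals $[\tau_k,\tau_k']$ on which
$\mathsf d\le\delta_2$, with $\tau_k\to\infty$, $\nu_{\tau_k}\to\nu_\infty$ and
$\mathsf d(\nu_{\tau_k'},\nu_\infty)=\delta_2$. By \eqref{eq:length}, the integral of
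$\eps+\eps^2$ over these intervals tends to zero.

Take $\phi=1$ in \eqref{eq:evolution}. By Lemma~\ref{lem:flux}, the derivative of
$\int\chi(\theta)\rho$ is $O(\eps+\eps^2)$ for each smooth $\chi$. Hence the distribution
of $\theta$ converges to that of $\nu_\infty$, uniformly on these intervals.

Next let $\phi$ be supported in $B_R$. Let $\chi$ equal $1$ near $\theta_i$ and $0$ near the
other angles. Cover the support of $\chi'$ by finitely many closed intervals whose triples
avoid all the angles. For large $k$, Lemma~\ref{lem:light} applies to each of them
throughout $[\tau_k,\tau_k']$. With $|H|\le1+|H|^2$, it gives
\[
\int_{M\cap B_R}|\chi'(\theta)||\nabla\theta|\le C\int_{M\cap B_{2R}}|H|^2\le C(\eps+\eps^2).
\]
So the derivative of $\int\phi\chi\rho$ is also $O(\eps+\eps^2)$. These two kinds of test
function determine the limit, and \eqref{eq:hyp} prevents escape of mass. Therefore
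$\nu_{\tau_k'}\to\nu_\infty$, a contradiction. This proves $\nu_\tau\to\nu_\infty$. Each
negative time slice of a tangent flow is a dilate of a limit of the $M_\tau$, so the
tangent flow is unique.

Now \eqref{eq:gradient} holds for all large $\tau$. Thus $m'\le-C^{-1}m^2$, and
$m\le C/\tau$. By \eqref{eq:length},
\[
\int_\tau^\infty(\eps+\eps^2)\le C/\log\tau .
\]
Integrating \eqref{eq:evolution} with $\chi=1$ gives the stated rate, and completes the
proof of Theorem~\ref{thm:main}.\qed

\end{document}
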